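\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\XX}{\mathscr X}
\newcommand{\YY}{\mathscr Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\wv}{\langle v\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\Nt}{|\hskip-0.04cm|\hskip-0.04cm|}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

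\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Incompressible limit with large density variations]{Uniform estimates and inhomogeneous incompressible Euler limit for the Boltzmann and Landau equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the hard-sphere Boltzmann equation and the Landau equation with hard or moderately soft potentials at low Mach number, for a gas whose density and temperature have variations of arbitrary size. We prove that strong solutions exist and remain bounded on a time interval which depends neither on the Mach number nor on the Reynolds number. The data may be large and ill-prepared, and no Hilbert expansion is used. The main tool is a hypocoercive norm built around a local Maxwellian with gradients of order one. We then derive the density-dependent incompressible Euler equations whenever the Reynolds number tends to infinity, at any speed. This holds for ill-prepared data in the whole space and, with a rate, for well-prepared data in the torus. At finite Reynolds number, the limit in the whole space is the ghost effect system.
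\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the derivation of incompressible fluid models from kinetic equations. When a gas moves slowly compared with the speed of sound, its pressure is almost constant. Its density and temperature need not be, since only their product is constrained. The natural inviscid model is therefore the \emph{inhomogeneous} incompressible Euler system. The rigorous theory of incompressible limits of kinetic equations, however, deals essentially with fluctuations around a global Maxwellian, so that the limit density is constant.

\smallskip
In the first part of the paper, we construct solutions with large density and temperature variations, and bound them uniformly in both the Mach and the Reynolds numbers. In the second part, we pass to the limit. The outcome is a kinetic counterpart of the theorems of M\'etivier and Schochet~\cite{MS} on the non-isentropic Euler equations and of Alazard~\cite{Alazard} on the full Navier-Stokes equations. Our starting point is the method used by Carrapatoso, Rachid and Tristani~\cite{CRT} near a global Maxwellian. One looks for a norm, uniformly equivalent to a weighted one, which retains the whole singular dissipation of the microscopic part. One uses it in direct energy estimates on the nonlinear equation, and combines the result with estimates of fluid type.

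\subsection{The kinetic model}

Let $\Omega$ be $\T^3$ or $\R^3$. The distribution $F=F(t,x,v)\ge0$, with $x\in\Omega$ and $v\in\R^3$, solves
\begin{equation}\label{eq:kin}
\eps\,\partial_tF+v\cdot\nabla F=\frac1\kappa\,Q(F,F),\qquad \kappa=\eps\nu,\qquad \eps,\nu\in(0,1].
\end{equation}
Here $\eps$ is the Mach number, $\kappa$ the Knudsen number and $1/\nu$ the Reynolds number. Unless otherwise indicated, derivatives are taken in $x$. The collision operator is either the hard-sphere Boltzmann operator
$$
Q(g,f)=Q^+(g,f)-Q^-(g,f)=\int_{\R^3\times\mathbf S^2}|(v-v_*)\cdot\varsigma|\,\big(g(v_*')f(v')-g(v_*)f(v)\big)\dd v_*\dd\varsigma,
$$
with $v'=v-((v-v_*)\cdot\varsigma)\varsigma$ and $v_*'=v+v_*-v'$, or the Landau operator
$$
Q(g,f)=\Div_v\big((\Phi*g)\nabla_vf-(\Phi*\nabla_vg)f\big),\qquad \Phi(z)=|z|^{\gamma}\big(|z|^2\,\mathrm{Id}-z\otimes z\big),
$$
with $-2\le\gamma\le1$.

We denote by $U(f):=\int f\,(1,v,|v|^2/2)\dd v$ the conserved moments of $f$ and by $m(f):=\int vf\dd v$ its momentum. We say that $f$ is \emph{microscopic} if $U(f)=0$. This is the case of $Q(f,g)+Q(g,f)$. The operator $Q$ vanishes on the Maxwellians
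$$
M_{\rho,w,T}(v):=\frac{\rho}{(2\pi T)^{3/2}}\,e^{-|v-w|^2/2T}.
$$
Following Liu, Yang and Yu~\cite{LYY}, we decompose
\begin{equation}\label{eq:dec}
F=M+\eps G,\qquad M=M_{\rho,\eps u,T},\qquad U(G)=0 .
\end{equation}
This defines the density $\rho$, the rescaled velocity $u$, the temperature $T$ and the pressure $P:=\rho T$.

We regard $M$ as a function of $\bU:=U(F)$, and set $\bar\bU:=U(M_{1,0,1})$. For $V\in\R^5$, let
$$
e(V):=M'(\bU)V=\varphi_VM .
$$
Then $\varphi_V$ is a combination of $1,v,|v|^2$, and $U(e(V))=V$. The linearized operator, the projector onto its kernel and the microscopic part are
$$
Lf:=Q(M,f)+Q(f,M),\qquad \pi f:=e(U(f)),\qquad f^\perp:=f-\pi f .
$$
They all depend on $(t,x)$ through $M$. The first Chapman-Enskog correction is the microscopic function $G_1:=L^{-1}(v\cdot\nabla M)^\perp$.

\subsection{Cauchy theory and uniform estimates}

Given a weight $w(v)>0$, we set
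$$
N_w(\varphi)^2:=\int\wv\varphi^2\,w\dd v\qquad\text{or}\qquad N_w(\varphi)^2:=\int\wv^\gamma\big(\wv^2\varphi^2+|\nabla_v\varphi|^2+|v\times\nabla_v\varphi|^2\big)\,w\dd v
$$
in the Boltzmann and Landau cases respectively. For $a>0$, let $\omega(v):=e^{-a|v|^2/2}$. We define Hilbert spaces $Y\subset X\subset Y'$ by
$$
|f|_X^2:=\int\frac{f^2}\omega\dd v,\qquad |f|_Y:=N_\omega(f/\omega),\qquad |f|_{Y'}:=\sup_{N_\omega(\varphi)\le1}\int f\varphi\dd v ,
$$
and we write $\XX^j:=H^j(\Omega;X)$ and $\YY^j:=H^j(\Omega;Y)$. The size of a distribution decomposed as in~\eqref{eq:dec} is measured by
$$
\cN(F):=\Big\|\Big(\rho-1,u,\frac{P-1}\eps\Big)\Big\|_{H^4}+\|G\|_{\XX^4}+\sqrt\nu\,\Big(\|(\rho-1,\eps u,P-1)\|_{H^5}+\eps\|G\|_{\XX^5}\Big).
$$
Our first result is the following.

\begin{theo}\label{theo:1}
Let $A\ge1$ be arbitrary and let $0<a<1/A$. There are $\eps_0,t_0,C>0$ such that for any $\eps\in(0,\eps_0]$, any $\nu\in(0,1]$ and any $F_{\rm in}\ge0$ satisfying
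\begin{equation}\label{eq:data}
\rho_{\rm in}\ge1/A\quad\text{and}\quad\cN(F_{\rm in})\le A,
\end{equation}
the following holds.

\smallskip\noindent
(i) Equation~\eqref{eq:kin} has a unique solution with initial datum $F_{\rm in}$ such that $F-M_{1,0,1}$ belongs to $C([0,t_0];\XX^5)\cap L^2(0,t_0;\YY^5)$. It satisfies
$$
F\ge0,\qquad \rho\ge1/C,\qquad \sup_{0\le t\le t_0}\cN(F(t))\le C .
$$

\noindent
(ii) Moreover,
$$
\int_0^{t_0}\Big(\frac1{\eps^2\nu}\|G-\nu G_1\|^2_{\YY^4}+\|G\|^2_{\YY^5}+\nu\Big\|\Big(u,\frac{P-1}\eps\Big)\Big\|^2_{H^5}\Big)\dd t\le C .
$$
\end{theo}

\begin{rem}
Let $\rho_0-1\in H^5$ with $\inf\rho_0>0$, and let $g^\eps$ be bounded in $\XX^5$. For small $\eps$, any nonnegative datum $M_{\rho_0,0,1/\rho_0}+\eps g^\eps$ satisfies~\eqref{eq:data} for some $A$, after decreasing $a$ if necessary. Neither the fluid part nor the microscopic part of $g^\eps$ has to be prepared, and the ratio between the largest and smallest temperatures is arbitrary.
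\end{rem}

\begin{rem}
As in~\cite{MS,Alazard}, the result is local in time, and $t_0$ depends on $A$. We use the inclusion $Y\subset X$, which excludes very soft potentials.
\end{rem}

For $\nu=1$ and $F=M_{1,0,1}+O(\eps)$, uniform estimates have been obtained by spectral methods~\cite{BU,GT}, by energy methods~\cite{Guo06} and by hypocoercivity~\cite{Briant,CRT}. Estimates around a nonconstant local Maxwellian are available in the theory of the compressible Euler limit, see~\cite{Caflisch,Lachowicz,GJJ} for the Boltzmann equation and~\cite{DYY,LLXZ} for the Landau equation. They concern the acoustic time scale, that is $t=O(\eps)$ in~\eqref{eq:kin}. The obstruction to longer times is the term $\eps^{-1}\iint f^2\,v\cdot\nabla M^{-1}$ in the basic energy identity, which is singular in $\eps$ and cubic in $v$. It is also a main difficulty in the steady problem studied by Esposito, Guo, Marra and Wu~\cite{EGMW}.

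\smallskip
Let us describe our strategy. At the linear level, we replace the weight $M^{-1}$ by $(M+\delta\omega)^{-1}$, with $\delta$ small and fixed. This removes the growth in $v$ and gives a norm equivalent to that of the fixed space $\XX^0$. The idea of bringing in a hotter global Maxwellian goes back to Caflisch~\cite{Caflisch}, who uses it to split the equation. The new weight destroys the orthogonality between $\pi f$ and $f^\perp$. We restore it at frequencies below $1/\kappa$ by a correction of the norm. At higher frequencies, the defect is absorbed by a hypocoercive functional of the type used in~\cite{DMS,CRT}. What remains of the singular term is, by parity, proportional to the \emph{momentum} of $f$ (Proposition~\ref{prop:hypo}).

At the nonlinear level, we apply this estimate to the derivatives of highest order. Their momentum is of size $\eps$, so the singular term is controlled by the viscous dissipation of~$u$. This bounds the error in the Chapman-Enskog approximation, which we then treat as a source in a fluid system. The fluid estimate gives back the viscous dissipation, and the loop closes for short times. The weights $\sqrt\nu$ in $\cN$ and the subtraction of the heat flux from the velocity are borrowed from Alazard~\cite{Alazard}.

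\subsection{The fluid model}

The inhomogeneous incompressible Euler equations read
\begin{equation}\label{eq:euler}
\partial_t\rho+u\cdot\nabla\rho=0,\qquad \rho(\partial_tu+u\cdot\nabla u)+\nabla\Pi=0,\qquad \Div u=0 .
\end{equation}
They are the case $\nu_0=0$ of the system
\begin{equation}\label{eq:lim}
\left\{
\begin{aligned}
&\partial_t\rho+\Div(\rho u)=0,\qquad \rho T=1,\qquad \Div u=\tfrac25\nu_0\Div(k\nabla T),\\
&\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla\Pi=\nu_0\Div(\lambda\sigma(u))-\nu_0^2\Div\big(\tau_1\nabla^2T+\tau_2\nabla T\otimes\nabla T\big),
\end{aligned}
\right.
\end{equation}
where $\sigma(u):=\nabla u+\nabla u^\top-\frac23(\Div u)\mathrm{Id}$. The viscosity $\lambda>0$, the conductivity $k>0$ and the thermal stress coefficients $\tau_1,\tau_2$ are smooth functions of $T$, defined in~\eqref{eq:CE} and~\eqref{eq:tau}. For $\nu_0>0$, this is the ghost effect system, obtained formally in~\cite{KGF,Sone,DEL,BLUY}. We refer to~\cite{Danchin} and~\cite{LST} for the Cauchy theory of these two systems.

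We call \emph{strong solution} of~\eqref{eq:lim} a distributional solution such that $\inf\rho>0$, $(\rho-1,u)\in L^\infty_tH^4$ and $\nu_0(\rho-1)\in L^\infty_tH^5$. Since the divergence of $u$ is prescribed, the initial conditions take the form
\begin{equation}\label{eq:ic}
\rho(0)=\rho_0,\qquad \mathbb P(\rho u)(0)=\mathbb P(\rho_0u_0),
\end{equation}
where $\mathbb P$ is the Leray projector.

\subsection{Hydrodynamical limit result}

\begin{theo}\label{theo:2}
Let $A,a,\eps_0,t_0$ be as in Theorem~\ref{theo:1}.

\smallskip\noindent
(i) Let $\Omega=\R^3$, $\eps_n\to0$ and $\nu_n\to\nu_0\in[0,1]$. Let $F^n$ be the solutions associated with data satisfying~\eqref{eq:data}, and assume that $(\rho^n_{\rm in},u^n_{\rm in})\to(\rho_0,u_0)$ in the sense of distributions. Then~\eqref{eq:lim}--\eqref{eq:ic} has a unique strong solution $(\rho^0,u^0)$ on $[0,t_0]$, and
$$
F^n\to M_{\rho^0,0,1/\rho^0}\ \text{ in }\ C([0,t_0];H^3_{\rm loc}(\R^3;X)),
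$$
$$
\Big(u^n,\frac{P^n-1}{\eps_n}\Big)\to(u^0,0)\ \text{ in }\ L^2(0,t_0;H^3_{\rm loc}(\R^3)).
$$
In particular, the limit solves~\eqref{eq:euler} as soon as $\nu_n\to0$.

\smallskip\noindent
(ii) Let $\Omega=\T^3$, and let $(\rho^0,u^0)$ be a strong solution of~\eqref{eq:euler} on $[0,t_1]\subset[0,t_0]$. For any solution given by Theorem~\ref{theo:1}, the quantity $\mathsf d(t):=\|(\rho-\rho^0,u-u^0,(P-1)/\eps)(t)\|_{L^2}$ satisfies
$$
\sup_{0\le t\le t_1}\mathsf d(t)\le C\big(\mathsf d(0)+\eps+\sqrt\nu\big),
$$
where $C$ depends only on $A$, $a$ and $(\rho^0,u^0)$.
\end{theo}

\begin{rem}
No relation between $\eps_n$ and $\nu_n$ is required. In (i), we do not need the pointwise decay of the initial entropy assumed in~\cite{MS,Alazard}. In the torus, acoustic waves do not disperse, and we make no claim on the limit of ill-prepared data.
\end{rem}

Let us compare this with the literature. The incompressible Euler equations with \emph{constant} density were derived from the Boltzmann equation by De Masi, Esposito and Lebowitz~\cite{DEL} through a Hilbert expansion; see~\cite{JK,KL} for more recent developments. Saint-Raymond obtained them by the relative entropy method, for well-prepared data in~\cite{SR03} and for ill-prepared data, under a control of large velocities, in~\cite{SR09}. An approach without expansion, based on a decomposition like~\eqref{eq:dec}, is due to Bae and Kim~\cite{BK}. Since the compressible Euler limit is known for fixed $\eps$, one can also reach~\eqref{eq:euler} from~\cite{Caflisch} and~\cite{MS} by a diagonal argument. This only covers sequences along which $\nu$ tends to zero fast enough compared with~$\eps$. For $\nu=1$, the ghost effect system was justified in one space dimension, around a monotone profile, by Huang, Wang, Wang and Yang~\cite{HWWY}, and in the steady case with small temperature variations in~\cite{EGMW}. We know of no published result giving a uniform lifespan for~\eqref{eq:kin} with large density variations and ill-prepared data, or deriving~\eqref{eq:euler} without a constraint between $\eps$ and $\nu$.

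\smallskip
The main point in the proof of (i) is the local decay of acoustic waves in a medium which varies in space and time. As in~\cite{MS}, we deduce it from the absence of eigenvalues for the operator with frozen coefficients. We use a time average in the spirit of the RAGE theorem (see~\cite{Feireisl} for its use in low Mach number limits), together with a theorem of Koch and Tataru~\cite{KT}.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} gathers estimates on the collision operator and the macroscopic equations. Section~\ref{sec:linear} contains the two linear estimates, one kinetic and one fluid. Theorem~\ref{theo:1} is proven in Section~\ref{sec:nonlinear} and Theorem~\ref{theo:2} in Section~\ref{sec:limit}. The local theory at fixed parameters is in Appendix~\ref{app}.

\section{Preliminary results}\label{sec:prelim}

We fix $A$ and $a$, then $T_+\in(A,1/a)$ and $a'\in(a,1/T_+)$. All Maxwellians have their parameters in
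$$
\cK:=\{(\rho,w,T):\ \Lambda^{-1}\le\rho\le\Lambda,\ \ |w|\le r_0,\ \ \Lambda^{-1}\le T\le T_+\},
$$
where $r_0>0$ is given by Lemma~\ref{lem:garding}. We take $\Lambda$ so large that, for small $\eps$, the data satisfying~\eqref{eq:data} stay in $\cK$ at a fixed distance from its boundary. We also write $\bU\in\cK$. The constants $c$, $C$ and those implicit in $\lesssim$ may depend on $\cK$ and $a$, but never on $\eps$ or $\nu$.

\subsection{Functional spaces}

We write $\|\cdot\|$ for the norm of $L^2(\Omega)$ or of $\XX^0$. Since $H^2\subset L^\infty$ and $H^1\subset L^4$,
\begin{equation}\label{eq:prod}
\Big\|\prod_i\partial^{\alpha_i}f_i\Big\|\lesssim\prod_i\|f_i\|_{H^4}\qquad\text{if }\ \max_i|\alpha_i|\le4\ \text{ and }\ \sum_i|\alpha_i|\le6 .
\end{equation}
This remains true if one of the orders equals $5$, provided that the corresponding factor is measured in $H^5$. If $\sum|\alpha_i|\le3$, one may replace $H^4$ by $H^3$. These rules and the usual tame estimates for products and compositions apply to Hilbert-valued functions.

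We shall constantly use
$$
J:=(1-\kappa^2\Delta)^{-1},\qquad \|f\|_-:=\|J^{1/2}f\|,\qquad \|f\|_{5,-}:=\|J^{1/2}f\|_{H^5},
$$
and the scalar product $(\cdot,\cdot)_-$ associated with $\|\cdot\|_-$. By Plancherel's theorem,
\begin{equation}\label{eq:J}
\|Jf\|\le\|f\|_-\le\|f\|,\qquad \kappa\|\nabla f\|_-\le\|f\|,\qquad \|(1-J)f\|\le\kappa\|\nabla f\|_- .
\end{equation}
The norm $\|\cdot\|_-$ is dual to $(\|f\|^2+\kappa^2\|\nabla f\|^2)^{1/2}$. Hence, with $[b]:=\|b\|_{L^\infty}+\kappa\|\nabla b\|_{L^\infty}$,
\begin{equation}\label{eq:mult}
\|bf\|_-\lesssim[b]\,\|f\|_-,\qquad \|bf\|_{5,-}\lesssim[b]\,\|f\|_{5,-}+\|\nabla b\|_{H^4}\|f\|_{H^4},
\end{equation}
the second bound following from the first and the Leibniz rule.

\subsection{Collision operator}

We use two classical facts. The first one is the bilinear estimate
\begin{equation}\label{eq:Q}
|Q(g,f)|_{Y'}\lesssim|g|_X|f|_Y+|g|_Y|f|_X .
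\end{equation}
See~\cite{GPS} for hard spheres, where it holds for $Q^+$ and $Q^-$ separately, and~\cite[proof of Proposition~4.2]{CRT} for the Landau operator. The second one is the continuity and coercivity of the Dirichlet form:
\begin{equation}\label{eq:gap}
\Big|\int\psi\,L(M\varphi)\dd v\Big|\lesssim N_M(\varphi)N_M(\psi),\qquad -\int\varphi\,L(M\varphi)\dd v\ge c\,N_M(\varphi-\bar\varphi)^2 ,
\end{equation}
where $\bar\varphi$ is the projection of $\varphi$ onto the span of $1,v,|v|^2$ in $L^2(M\dd v)$; see~\cite{Grad,DL,Guo02}. These facts are usually stated for $M_{1,0,1}$. They extend to $\omega$, and uniformly to $\cK$, by dilation and translation in $v$. Note that the form $|\xi|^2+|v\times\xi|^2$ is changed into an equivalent one by a bounded translation.

The map $\bU\mapsto M$ is smooth with values in $Y$. Thus $L:Y\to Y'$ is bounded and depends smoothly on $\bU$. If $\bU$ depends on $x$, the product rules give
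\begin{equation}\label{eq:comm}
\|[\partial^\alpha,L]f\|_{L^2(Y')}\le C(\|\bU-\bar\bU\|_{H^4})\times
\begin{cases}\|f\|_{\YY^{|\alpha|-1}}&\text{if }1\le|\alpha|\le4,\\ \|\bU-\bar\bU\|_{H^5}\|f\|_{\YY^4}&\text{if }|\alpha|=5.\end{cases}
\end{equation}

\begin{lem}\label{lem:garding}
There are $r_0,R_0>0$ such that, for $\bU\in\cK$,
\begin{equation}\label{eq:garding}
\int\varphi\,L(\omega\varphi)\dd v\le-c\,N_\omega(\varphi)^2+C\int_{|v|\le R_0}\varphi^2\dd v .
\end{equation}
The same holds with $Lf$ replaced by $Q^+(M,f)+Q^+(f,M)-Q^-(M,f)$ for hard spheres, and by $Q(M,f)$ in the Landau case.
\end{lem}

\begin{proof}
By~\eqref{eq:Q}, a bulk velocity $w$ changes the left-hand side by $O(|w|)N_\omega(\varphi)^2$. We may thus assume $w=0$ and take $r_0$ small at the end. Recall that $1/T-a\ge c$.

For hard spheres, $Q^-(M,f)$ is the product of $f$ by a function comparable to $\wv$. By Grad's formulas~\cite{Grad}, each of the three other terms of $L$, once conjugated by $\sqrt M$, has a kernel bounded by
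$$
C\big(|v-v_*|+|v-v_*|^{-1}\big)e^{-\Xi/8T},\qquad \Xi:=|v-v_*|^2+\frac{(|v|^2-|v_*|^2)^2}{|v-v_*|^2}\ge2\big||v|^2-|v_*|^2\big| .
$$
Conjugating by $\sqrt\omega$ instead multiplies the kernel by at most $e^{(1/T-a)\Xi/8}$. The result is dominated by an integrable function of $v-v_*$, so these three terms are bounded on $X$. The left-hand side of~\eqref{eq:garding} is then at most $\int(C-c\wv)\varphi^2\omega\dd v$, which proves the claim.

In the Landau case, let $\mathbf A:=\Phi*M$. By~\cite{DL}, $\mathbf A\xi\cdot\xi$ is comparable to $\wv^\gamma(|\xi|^2+|v\times\xi|^2)$. Since $\Phi(z)z=0$, we have $\Phi*\nabla_vM=-\mathbf Av/T$. Therefore $\Div_v(\mathbf Av)=O(\wv^\gamma)$ and
$$
\int\varphi\,Q(M,\omega\varphi)\dd v=-\int\mathbf A\nabla_v\varphi\cdot\nabla_v\varphi\,\omega\dd v-\frac12\Big(\frac1T-a\Big)\int\big(a\,\mathbf Av\cdot v-\Div_v(\mathbf Av)\big)\varphi^2\omega\dd v .
$$
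This expression satisfies~\eqref{eq:garding}. Next, $|\Phi*f|+|(\Div\Phi)*f|\lesssim\wv^3\|\wv^5f\|_{L^2_v}$, because $\gamma\ge-2$. It follows that
$$
\Big|\int\varphi\,Q(\omega\varphi,M)\dd v\Big|\lesssim\|\wv^5\omega\varphi\|_{L^2_v}N_\omega(\varphi).
$$
For large $R_0$, the part of $\|\wv^5\omega\varphi\|_{L^2_v}$ coming from $|v|>R_0$ is an arbitrarily small multiple of $N_\omega(\varphi)$. We conclude by Young's inequality.
\end{proof}

We choose $r_0$ so that the lemma also holds with $a$ replaced by $a'$ or $a/2$. We now introduce the weight
$$
\mu:=M+\delta\omega,\qquad 0<\delta\le1 .
$$
For fixed $\delta$, the norms $(\int f^2/\mu\dd v)^{1/2}$ and $N_\mu(f/\mu)$ are equivalent to those of $X$ and $Y$. Indeed, $\delta\le\mu/\omega\le C$, and $\xi=\nabla_v\log(\mu/\omega)$ satisfies $|\xi|+|v\times\xi|\lesssim\wv$.

\begin{lem}\label{lem:mu}
There are $c,C>0$ such that, for all sufficiently small $\delta$ and all $\bU\in\cK$,
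\begin{equation}\label{eq:mu}
\Big|\int\psi\,Lf\dd v\Big|\le C\,N_\mu(f/\mu)N_\mu(\psi),\qquad \int\frac{f\,Lf}\mu\dd v\le-c\,N_\mu(f/\mu)^2\quad\text{if }U(f)=0 .
\end{equation}
Moreover, $L$ is an isomorphism between the microscopic subspaces of $Y$ and $Y'$, and $L^{-1}$ depends smoothly on $\bU$.
\end{lem}

\begin{proof}
Write $f=\mu\varphi$. Then $Lf=L(M\varphi)+\delta L(\omega\varphi)$ and $N_\mu^2=N_M^2+\delta N_\omega^2$. The first bound follows from~\eqref{eq:Q} and~\eqref{eq:gap}. If $f$ is microscopic, then $U(M\varphi)=-\delta U(\omega\varphi)$, whence $N_M(\bar\varphi)\lesssim\delta N_\omega(\varphi)$. The last term of~\eqref{eq:garding} is $O(N_M(\varphi)^2)$. Thus~\eqref{eq:gap} and~\eqref{eq:garding} give
$$
-\int\varphi\,Lf\dd v\ge(c-C\delta)\big(N_M(\varphi)^2+\delta N_\omega(\varphi)^2\big).
$$

Given a microscopic $S\in Y'$, the Lax-Milgram theorem provides a microscopic $f\in Y$ such that $\int(Lf-S)g/\mu\dd v=0$ for all microscopic $g\in Y$. The same identity holds when $g/\mu$ is a combination of $1,v,|v|^2$. These two kinds of functions span $Y$, so $Lf=S$. The microscopic subspaces do not depend on $\bU$, and the smoothness follows.
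\end{proof}

\subsection{Macroscopic equations}

For a microscopic function $g$, we define the stress and the heat flux
$$
\Sigma(g):=\int v\otimes v\,g\dd v,\qquad q(g):=\frac12\int|v-\eps u|^2(v-\eps u)\,g\dd v=\frac12\int|v|^2v\,g\dd v-\eps\Sigma(g)u .
$$
The classical Chapman-Enskog computation, which only uses Galilean and rotational invariance and~\eqref{eq:gap}, gives smooth functions $\lambda,k>0$ such that
\begin{equation}\label{eq:CE}
\Sigma(G_1)=-\eps\lambda(T)\sigma(u),\qquad q(G_1)=-k(T)\nabla T .
\end{equation}
We define an entropy variable $s$ and a pressure variable $p$ by
$$
\zeta:=P^{1/5}=1+\frac{\eps p}5,\qquad T=e^s\zeta^2,\qquad \rho=e^{-s}\zeta^3 .
$$
Then $\bV:=(s,\eps u,\eps p)$ and $\bU$ are related by a diffeomorphism independent of $\eps$, which maps $0$ to $\bar\bU$. We can write $G_1=\Gamma(\bV)\nabla\bV$. By Lemma~\ref{lem:mu} with $a'$ in place of $a$, the coefficients of $\wv\Gamma$ are smooth functions of $\bV$ with values in $Y$.

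Let $F$ solve~\eqref{eq:kin}. The conservation laws are
\begin{equation}\label{eq:cons}
\eps\partial_t\bU+\Div\cF(\bU)+\eps\Div U(vG)=0,\qquad \cF(\bU):=U(vM).
\end{equation}
In terms of $\bU=(\rho,m,E)$, where $m=\eps\rho u$, the Euler flux is
$$
\cF=\Big(m,\ \frac{m\otimes m}\rho+\Big(\frac{2E}3-\frac{|m|^2}{3\rho}\Big)\mathrm{Id},\ \Big(\frac{5E}3-\frac{|m|^2}{3\rho}\Big)\frac m\rho\Big).
$$
In particular, for some smooth matrix $\cB$,
\begin{equation}\label{eq:flux}
\cF(\bU)-\cB(\bU)m\quad\text{is linear in }\bU .
\end{equation}
With $D_t:=\partial_t+u\cdot\nabla$, system~\eqref{eq:cons} is equivalent to
\begin{equation}\label{eq:fluid}
\left\{
\begin{aligned}
&D_ts=h:=-\frac2{5P}\big(\Div q(G)+\eps\Sigma(G):\nabla u\big),\\
&D_tu+\frac\zeta\eps\,e^s\nabla p=-\frac1{\eps\rho}\Div\Sigma(G),\\
&D_tp+\frac{5\zeta}{3\eps}\Div u=\frac{5\zeta}{3\eps}\,h .
\end{aligned}
\right.
\end{equation}
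Finally, $\pi(\eps\partial_t+v\cdot\nabla)M=-\eps\pi(v\cdot\nabla G)$ and $(\partial_tM)^\perp=0$. Hence
\begin{equation}\label{eq:G}
(\eps\partial_t+v\cdot\nabla)G=\frac1\kappa L(G-\nu G_1)+\pi(v\cdot\nabla G)+\frac1\nu Q(G,G).
\end{equation}

\section{Estimates on the linearized problem}\label{sec:linear}

In this section, $\bU=\bU(t,x)\in\cK$ is a given field, which is not assumed to solve any equation. Energy identities are justified as usual, by regularizing in $x$ and truncating in $v$.

\subsection{Hypocoercivity estimates}

\begin{prop}\label{prop:hypo}
There is $c_0>0$ with the following property. Assume that
$$
\|\nabla\bU\|_{L^\infty}+\|\partial_t\bU\|_{L^\infty}+\|u\|_{W^{1,\infty}}\le K,\qquad 1\le K\le c_0/\eps .
$$
Then there is a time-dependent norm $\Nt\cdot\Nt$ on $\XX^0$, equivalent to $\|\cdot\|$ uniformly in $t,\eps,\nu,K$, such that any solution $f\in C_t\XX^0\cap L^2_t\YY^0$ of
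$$
(\eps\partial_t+v\cdot\nabla)f=\frac1\kappa Lf+S,\qquad S\in L^2_{t,x}(Y'),
$$
satisfies
\begin{multline}\label{eq:hypo}
\eps\ddt\Nt f\Nt^2+c\Big(\frac1\kappa\|f^\perp\|^2_{\YY^0}+\kappa\|\nabla U(f)\|_-^2\Big)\\
\le C\kappa\|S\|^2_{L^2(Y')}+C\big(\|U(S)\|+K\|m(f)\|+\eps K^2\|f\|\big)\|f\| .
\end{multline}
\end{prop}

\begin{proof}
In this proof, only the constants denoted by $C_\delta$ or $O_\delta$ depend on $\delta$. We set $\langle f,g\rangle_\mu:=\iint fg/\mu$, with norm $\|\cdot\|_\mu$, and
$$
U:=U(f),\qquad V:=JU,\qquad \cQ:=\kappa^{-1}Lf+S .
$$
We also use the quantities
$$
D_1:=\frac1\kappa\big\|N_\mu(f^\perp/\mu)\big\|,\qquad D_2:=\|\nabla U\|_-,\qquad Z:=\|S\|_{L^2(Y')}+K\|f\|,
$$
$$
\mathcal R:=\big(\|U(S)\|+K\|m(f)\|+\eps K^2\|f\|\big)\|f\| .
$$
Uniformly in $\delta$, the polynomial moments of a function $g$ are $O(\|g\|_\mu)$ in $L^2$, and $\|e(W)\|_\mu\lesssim\|W\|$ for any $W:\Omega\to\R^5$.

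\medskip\noindent
\textit{Step 1. A corrected energy.}
Let $\chi:=\delta\omega/\mu=1-M/\mu$ and $b(W,g):=\iint\chi\varphi_Wg$. Then
\begin{equation}\label{eq:defect}
\langle e(W),g\rangle_\mu=\iint\varphi_Wg-b(W,g),
\end{equation}
so $b$ measures the lack of orthogonality between macroscopic and microscopic functions. We have $\chi^2\mu\le\delta\omega$ and $|\nabla_v\chi|+|\nabla_{\bU}\chi|\lesssim\wv^2\chi$. Therefore $N_\mu(\chi\psi)\lesssim\sqrt\delta$ for any fixed polynomial $\psi$. The Cauchy-Schwarz inequality, an integration by parts in $x$ and~\eqref{eq:mu} then give
\begin{equation}\label{eq:b}
\begin{gathered}
|b(W,g)|\lesssim\sqrt\delta\,\|W\|\|g\|_\mu,\qquad |b(W,v\cdot\nabla g)|\lesssim\sqrt\delta\,(\|\nabla W\|+K\|W\|)\|g\|_\mu,\\
|b(W,\cQ)|\le\big(C\sqrt\delta\,D_1+C_\delta Z\big)\|W\| .
\end{gathered}
\end{equation}
We define
$$
E_0:=\|f\|_\mu^2+2b(V,f)-b(V,e(V))=(1+O(\sqrt\delta))\|f\|^2_\mu .
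$$

\medskip\noindent
\textit{Step 2. Evolution of $E_0$.}
Let $g:=f-e(V)=f^\perp+e(U-V)$. We use~\eqref{eq:defect} and the symmetry of $b(W,e(W'))$. The time derivatives of the coefficients contribute $O_\delta(\eps K\|f\|^2)$, and $\iint\varphi_U\cQ=O(\|U(S)\|\|f\|)$. We obtain
\begin{align*}
\frac\eps2\ddt E_0&=\langle\cQ,f^\perp\rangle_\mu+\big[-b(U-V,\cQ)+b(\eps\partial_tV,g)-b(V,v\cdot\nabla g)\big]\\
&\quad+\Big[\frac12\iint f^2\,v\cdot\nabla\mu^{-1}-b(V,v\cdot\nabla e(V))\Big]+O_\delta(\mathcal R)\\
&=:I_1+I_2+I_3+O_\delta(\mathcal R).
\end{align*}
By Lemma~\ref{lem:mu}, $I_1\le\kappa(-cD_1^2+C_\delta ZD_1)$.

The moments satisfy $\eps\partial_tU+\Div U(ve(U))+\Div U(vf^\perp)=U(S)$. Hence~\eqref{eq:J} and~\eqref{eq:mult} yield
$$
\|U-V\|\le\kappa D_2,\quad\ \|\nabla V\|\le D_2,\quad\ \|g\|_\mu\lesssim\kappa(D_1+D_2),\quad\ \|\eps\partial_tV\|\lesssim D_1+D_2+Z .
$$
From~\eqref{eq:b}, we deduce
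$$
|I_2|\le\kappa\big(C\sqrt\delta\,(D_1+D_2)^2+C_\delta Z(D_1+D_2)\big).
$$

We turn to $I_3$. Since $M/\omega$ decays like a Gaussian, $|v\cdot\nabla\mu^{-1}|\le C_\delta K/\omega$. Replacing $f^2$ by $e(U)^2$ thus costs at most $C_\delta K\|f^\perp\|\|f\|\le C_\delta\kappa ZD_1$. Moreover,
$$
-b(V,v\cdot\nabla e(V))=\frac12\iint e(V)^2\,v\cdot\nabla(\chi/M).
$$
We are left with two terms of the form $\iint e(W)^2\,v\cdot\nabla\varpi$, where $W\in\{U,V\}$ and $\varpi\in\{\mu^{-1},\chi/M\}$. The weight $\varpi$ depends on $x$ through $(\rho,\eps u,T)$. The contribution of $\nabla(\eps u)$ is $O_\delta(\eps K\|W\|^2)$. In the contribution of $\nabla(\rho,T)$, we set the bulk velocity to zero in all coefficients, with an error $O_\delta(\eps K^2\|W\|^2)$. The factor $v\cdot\nabla\varpi$ is then odd in $v$. Only the product of the odd and even parts of $e(W)$ survives, and the odd part is linear in the momentum component of $W$. This component is $m(f)$ or $Jm(f)$. Therefore
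$$
|I_3|\le C_\delta(\kappa ZD_1+\mathcal R).
$$

\medskip\noindent
\textit{Step 3. Macroscopic dissipation.}
Define $(n,w,\theta)$ by
$$
\varphi_U=\frac n\rho+\frac{w\cdot(v-\eps u)}T+\frac\theta T\Big(\frac{|v-\eps u|^2}{2T}-\frac32\Big).
$$
By~\eqref{eq:mult}, $\|\nabla(n,w,\theta)\|_-$ is comparable to $D_2$, up to $O(Z)$. Let $\Theta:=D_1+Z+\eps KD_2$. Taking moments of the equation, we find
\begin{gather*}
\eps\partial_tn+\rho\Div w=O(\Theta),\qquad \eps\partial_tw+\frac T\rho\nabla n+\nabla\theta=O(\Theta),\qquad \eps\partial_t\theta+\frac23T\Div w=O(\Theta),\\
\eps\partial_t\Sigma(f^\perp)+P\sigma(w)=O(\Theta),\qquad \eps\partial_tq(f^\perp)+\frac52P\nabla\theta=O(\Theta),
\end{gather*}
where the errors are measured in $\|\cdot\|_-$. They are of four kinds. Derivatives of the coefficients and moments of $S$ are $O(Z)$. Divergences of moments of $f^\perp$ are $O(D_1)$ by~\eqref{eq:J}. Moments of $\kappa^{-1}Lf$ are $O(D_1)$ by~\eqref{eq:mu}. The terms $\eps u\cdot\nabla(n,w,\theta)$ are $O(\eps K(D_2+Z))$ by~\eqref{eq:mult}.

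For $\eta_1\in(0,1)$, set
$$
E_1:=\kappa\Big[\big(P^{-1}\Sigma(f^\perp),\sigma(w)\big)_-+\big(P^{-1}q(f^\perp),\nabla\theta\big)_-+\eta_1\big(\rho T^{-1}w,\nabla n\big)_-\Big].
$$
By~\eqref{eq:J}, $|E_1|\lesssim\|f\|_\mu^2$. We differentiate $E_1$, and integrate by parts in $x$ whenever the time derivative falls on the second factor. This gives
\begin{align*}
\frac\eps\kappa\ddt E_1\le{}&-\|\sigma(w)\|_-^2-\frac52\|\nabla\theta\|_-^2-\eta_1\|\nabla n\|_-^2\\
&+C\eta_1\big(\|\nabla\theta\|_-\|\nabla n\|_-+\|\nabla w\|_-^2\big)+C\Theta(D_2+\Theta).
\end{align*}
Korn's inequality $\|\sigma(w)\|_-^2\ge2\|\nabla w\|^2_-$ follows from Plancherel's theorem. Choosing $\eta_1$ and then $c_0$ small, independently of $\delta$, we get
$$
\eps\ddt E_1\le\kappa\big(-cD_2^2+CD_1^2+CZ^2\big).
$$

\medskip\noindent
\textit{Step 4. Conclusion.}
Let $\Nt f\Nt^2:=E_0+\eta_2E_1$. We have shown that
\begin{align*}
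\eps\ddt\Nt f\Nt^2\le{}&-\kappa\big((c-C\eta_2)D_1^2+c\eta_2D_2^2\big)+C\kappa\sqrt\delta\,(D_1+D_2)^2\\
&+C_\delta\kappa Z(D_1+D_2+Z)+C_\delta\mathcal R .
\end{align*}
We fix $\eta_2$ small, and then $\delta$ small. The norm $\Nt\cdot\Nt$ is then equivalent to $\|\cdot\|$. Estimate~\eqref{eq:hypo} follows from Young's inequality and $\kappa\le\eps$.
\end{proof}

From now on, $\delta$ is fixed.

\subsection{Acoustic estimates}

Let $\beta:=\frac25kT/P$. For a pair $W=(w,r)$ made of a vector field and a scalar function, we define
$$
\cA W:=\Big(e^s\nabla r,\ \frac53\Div w\Big),\qquad \cV W:=\Big(\frac1\rho\Div(\lambda\sigma(w)),\ \frac{2\zeta}3\Div\Big(\frac\beta\zeta\nabla r\Big)\Big).
$$
The operator $\cA$ is skew-adjoint for the scalar product $(W,W')_s:=\int(e^{-s}w\cdot w'+\frac35rr')\dd x$.

\begin{prop}\label{prop:fluid}
Assume that $\|\bV\|_{H^4}+\sqrt\nu\|\bV\|_{H^5}\le K_1$ and $\|(u,p)\|_{H^4}\le K_2$ on $[0,t]$, and that $h:=D_ts\in L^2_tH^4$. If $W\in C_tH^4\cap L^2_tH^5$ solves
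\begin{equation}\label{eq:W}
D_tW+\frac\zeta\eps\cA W=\nu\cV W+\sqrt\nu\,R,
\end{equation}
then
$$
\|W\|^2_{L^\infty_tH^4}+\nu\|W\|^2_{L^2_tH^5}\le C(K_1)\,e^{C(K_1,K_2)\int_0^t(1+\|h\|_{H^4})}\Big(\|W(0)\|^2_{H^4}+\|R\|^2_{L^2_tH^3}\Big).
$$
\end{prop}

\begin{proof}
We write $C'=C(K_1)$ and $C''=C(K_1,K_2)$.

\medskip\noindent
\textit{Step 1. Estimate in $L^2$.}
The singular term is harmless:
$$
\frac1\eps(\zeta\cA W,W)_s=\frac1\eps\int\zeta\Div(rw)\dd x=-\frac15\int r\,w\cdot\nabla p\dd x .
$$
By Korn's inequality, $(\cV W,W)_s\le-c\|W\|^2_{H^1}+C'\|W\|^2$. If a further source $R_0$ is added to~\eqref{eq:W}, we therefore have
\begin{equation}\label{eq:L2}
\ddt(W,W)_s+c\nu\|W\|^2_{H^1}\le C''(1+\|h\|_{L^\infty})\|W\|^2+C'\|R\|^2_{H^{-1}}+C\|R_0\|\|W\| .
\end{equation}

\medskip\noindent
\textit{Step 2. An elliptic operator commuting with $\cA$.}
As in~\cite{MS}, we rely on powers of $\cA$ and on the vorticity $\curl(e^{-s}w)$. We combine them into
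$$
\cP W:=-\frac35\cA^2W+\Big(\curl\big(e^{2s}\curl(e^{-s}w)\big),\ 0\Big).
$$
The second term gives zero when composed with $\cA$ on either side. Hence $\cP\cA=\cA\cP$. Since $\frac35\cA^2W=(e^s\nabla\Div w,\Div(e^s\nabla r))$, the principal part of $\cP$ is the scalar operator $-e^s\Delta$. Consequently, $\cP^2=e^{2s}\Delta^2+\cP'$, where $\cP'W$ is a linear combination of terms
$$
e^{2s}\,\partial^{\alpha_1}s\cdots\partial^{\alpha_j}s\;\partial^{\alpha_0}W,\qquad j\ge1,\quad|\alpha_1|,\dots,|\alpha_j|\ge1,\quad\sum_{i=0}^j|\alpha_i|=4 .
$$
The product rules give $\|\cP'W\|\le C'\|W\|_{H^3}$ and $\sqrt\nu\|\cP'W\|_{H^1}\le C'\|W\|_{H^4}$. By interpolation, $W_4:=\cP^2W$ satisfies
\begin{equation}\label{eq:ell}
\frac1{C'}\|W\|_{H^4}\le\|W\|+\|W_4\|\le C'\|W\|_{H^4},\qquad \sqrt\nu\|W\|_{H^5}\le C'\big(\sqrt\nu\|W_4\|_{H^1}+\|W\|_{H^4}\big).
\end{equation}

\medskip\noindent
\textit{Step 3. Commutators.}
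Since $[\cP^2,\zeta]=\frac\eps5[\cP^2,p]$, we have
$$
D_tW_4+\frac\zeta\eps\cA W_4=\nu\cV W_4+\sqrt\nu\big(\cP^2R+\sqrt\nu\,[\cP^2,\cV]W\big)+[D_t,\cP^2]W-\frac15[\cP^2,p]\cA W .
$$
By Step 2, $\|\cP^2R\|_{H^{-1}}\le C'\|R\|_{H^3}$.

Using $D_t\partial^\alpha s=\partial^\alpha h+[u\cdot\nabla,\partial^\alpha]s$, we expand the last two terms into products of derivatives of $s,u,p,h,W$. Each derivative has order at most $4$, and the total order is at most $5$. By~\eqref{eq:prod}, these terms are bounded in $L^2$ by $C''(1+\|h\|_{H^4})\|W\|_{H^4}$.

As the principal part of $\cP^2$ is scalar, $[\cP^2,\cV]W$ is a sum of terms
$$
g(\bV)\,\partial^{\alpha_1}\bV\cdots\partial^{\alpha_j}\bV\;\partial^{\alpha_0}W
$$
of total order $6$, with $g$ smooth and $|\alpha_0|\le5$. If $|\alpha_0|=5$, or if one derivative of $\bV$ has order $6$, we put this factor in $H^{-1}$; the product of the other ones is bounded and Lipschitz. In all other cases,~\eqref{eq:prod} applies. Thus
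$$
\sqrt\nu\,\|[\cP^2,\cV]W\|_{H^{-1}}\le C'\sqrt\nu\,(1+\|\bV\|_{H^5})\|W\|_{H^4}\le C'\|W\|_{H^4}.
$$
We apply~\eqref{eq:L2} to $W$ and to $W_4$, and conclude by~\eqref{eq:ell} and Gronwall's lemma.
\end{proof}

\section{Cauchy theory and uniform estimates for the nonlinear problem}\label{sec:nonlinear}

Let $F$ be a solution on $[0,t]$, with $t\le1$, having the regularity stated in Theorem~\ref{theo:1}. To avoid a loss of derivatives, we regularize the Chapman-Enskog correction:
$$
G^\flat:=\Gamma(\bV)\nabla J\bV,\qquad H:=G-\nu G^\flat .
$$
We introduce two levels of energy and dissipation,
\begin{align*}
\cE_1&:=\|s\|^2_{H^4}+\nu\|\bU-\bar\bU\|^2_{H^5}+\nu\eps^2\|G\|^2_{\XX^5},&\cD_1&:=\|G\|^2_{\YY^5}+\nu^2\|\nabla\bU\|^2_{5,-},\\
\cE_2&:=\|H\|^2_{\XX^4}+\|(u,p)\|^2_{H^4},&\cD_2&:=\frac1{\eps^2\nu}\|H\|^2_{\YY^4}+\nu\|(u,p)\|^2_{H^5},
\end{align*}
and we set $\mathsf N_i(t):=\sup_{[0,t]}\cE_i+\int_0^t\cD_i$. Throughout this section, we assume that
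\begin{equation}\label{eq:boot}
\bU\in\cK\ \text{ on }[0,t],\qquad \mathsf N_1(t)\le B_1,\qquad \mathsf N_2(t)\le B_2 .
\end{equation}
The dependence of the constants matters. We denote by $C_0$ those depending only on $A$ and $a$, by $C_1$ those depending also on $B_1$, and by $C_B$ those depending also on $B_2$. We always take $t$ and $\eps$ small in terms of $B_1$ and $B_2$. Our aim is to prove that $\mathsf N_1\le C_0$ and $\mathsf N_2\le C_1$.

The letter $\varrho$ stands for any function of time such that
$$
0\le\varrho\le C_B\big(1+\eps(\cD_1+\cD_2)^{1/2}\big),\qquad\text{so that}\qquad\int_0^t\varrho^2\le C_B(t+\eps^2).
$$

\subsection{Basic estimates}

\begin{lem}\label{lem:basic}
Under~\eqref{eq:boot}, there holds
\begin{gather}
\|\bV\|_{H^4}+\sqrt\nu\,\|\bV\|_{H^5}+\sqrt\nu\,\|\eps\partial_t(\bU,\bV)\|_{H^4}\le C_1,\qquad \|G\|_{\XX^4}+\|\partial_t\bU\|_{H^3}\le C_B,\label{eq:B1}\\
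\nu^{-1/2}\|G\|_{\YY^4}\le\varrho,\label{eq:B2}\\
\nu\|(\nabla\bV,\eps\partial_t\bV)\|_{5,-}+\|h\|_{H^4}\le C_1\cD_1^{1/2}+\varrho .\label{eq:B3}
\end{gather}
\end{lem}

\begin{proof}
The first bound follows from $\eps^2B_2\le1$, the tame composition estimate and~\eqref{eq:cons}. It implies $\sqrt\nu\|G^\flat\|_{\YY^4}\le C_1$. Since $G=\nu G^\flat+H$, we obtain the bound on $\|G\|_{\XX^4}$ and~\eqref{eq:B2}. Next, $\cF(\bU)-\cF(\bar\bU)$ vanishes when $u=p=0$, so it is bounded by $C_B\eps$ in $H^4$. By~\eqref{eq:cons}, this gives the bound on $\partial_t\bU$.

By~\eqref{eq:J}, we have $\nu\eps\|\Div U(vG)\|_{5,-}\lesssim\|G\|_{\XX^5}$. The first part of~\eqref{eq:B3} then follows from~\eqref{eq:cons}, the chain rule and~\eqref{eq:mult}, in which the last term is at most $C_1/\nu$. Finally,
$$
\|h\|_{H^4}\le C_1\big(\|G\|_{\XX^5}+\|\eps u\|_{H^5}\|G\|_{\XX^4}\big)\le C_1\big(\cD_1^{1/2}+\nu^{-1/2}\|G\|_{\YY^4}\big).\qedhere
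$$
\end{proof}

In particular, Proposition~\ref{prop:hypo} applies with $K=C_B$.

\subsection{Derivatives of highest order}

\begin{lem}\label{lem:top}
Under~\eqref{eq:boot}, $\mathsf N_1(t)\le C_0$.
\end{lem}

\begin{proof}
\textit{Step 1. Lower order terms.}
The transport estimate for $D_ts=h$ reads
$$
\ddt\|s\|_{H^4}\lesssim\|u\|_{H^4}\|s\|_{H^4}+\|h\|_{H^4}.
$$
By~\eqref{eq:B3}, $\|s\|_{H^4}\le C_0+C_B\sqrt t$. For small $t$ and $\eps$, we deduce
$$
\|s\|_{H^4}+\|\bU-\bar\bU\|_{H^4}+\eps\|G\|_{\XX^4}\le C_0 .
$$
Also, $\|G\|_{\YY^4}+\nu\|\nabla\bU\|_{H^4}\le\varrho$. It remains to treat the derivatives of order five.

\medskip\noindent
\textit{Step 2. The equation.}
For $|\alpha|=5$, let
$$
f_\alpha:=e(\partial^\alpha\bU)+\eps\partial^\alpha G=\partial^\alpha F-r_\alpha,\qquad r_\alpha:=\partial^\alpha M-e(\partial^\alpha\bU).
$$
Then $U(f_\alpha)=\partial^\alpha\bU$ and $f_\alpha^\perp=\eps\partial^\alpha G$. The remainder $r_\alpha$ is microscopic. It is a sum of terms $M^{(j)}(\bU)[\partial^{\alpha_1}\bU,\dots,\partial^{\alpha_j}\bU]$ of total order $5$, with $1\le|\alpha_i|\le4$. Differentiating~\eqref{eq:kin}, we find $(\eps\partial_t+v\cdot\nabla)f_\alpha=\kappa^{-1}Lf_\alpha+S_\alpha$, where
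$$
\nu S_\alpha=[\partial^\alpha,L]G+\eps\,\partial^\alpha Q(G,G)-\nu(\eps\partial_t+v\cdot\nabla)r_\alpha .
$$
We multiply~\eqref{eq:hypo} by $\nu/\eps$ and use $\sqrt\nu\|f_\alpha\|\le C_1$. With $m=\eps\rho u$, this gives
\begin{multline}\label{eq:top}
\ddt\big(\nu\Nt f_\alpha\Nt^2\big)+c\big(\|\partial^\alpha G\|^2_{\YY^0}+\nu^2\|\nabla\partial^\alpha\bU\|_-^2\big)\\
\le C\|\nu S_\alpha\|^2_{L^2(Y')}+C_B\Big(1+\frac{\sqrt\nu}\eps\big(\|U(S_\alpha)\|+\|m\|_{H^5}\big)\Big).
\end{multline}

\medskip\noindent
\textit{Step 3. The source terms.}
By~\eqref{eq:comm},~\eqref{eq:Q} and~\eqref{eq:prod}, the three parts of $\nu S_\alpha$ are bounded in $L^2(Y')$ respectively by
$$
C_1\nu^{-1/2}\|G\|_{\YY^4},\qquad C\eps\big(\|G\|_{\XX^5}\|G\|_{\YY^4}+\|G\|_{\XX^4}\|G\|_{\YY^5}\big),\qquad C_1\nu\big(\|\eps\partial_t\bU\|_{H^4}+\|\bU-\bar\bU\|_{H^5}\big).
$$
Since $\eps\|G\|_{\XX^5}\le C_1\nu^{-1/2}$, Lemma~\ref{lem:basic} shows that $\|\nu S_\alpha\|_{L^2(Y')}\le\varrho$.

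The only part of $S_\alpha$ which is not microscopic is $v\cdot\nabla r_\alpha$. Hence
$$
U(S_\alpha)=-\Div\big(\partial^\alpha\cF(\bU)-\cF'(\bU)\partial^\alpha\bU\big).
$$
By~\eqref{eq:flux}, we may replace $\cF$ by $\cB(\bU)m$ in this formula. We obtain products of total order~$6$, with no derivative of order $6$, each containing $m$ or one of its derivatives. By~\eqref{eq:prod},
$$
\|U(S_\alpha)\|+\|m\|_{H^5}\le C_1\big(\|m\|_{H^5}+\|m\|_{H^4}\|\bU-\bar\bU\|_{H^5}\big)\le C_B\frac\eps{\sqrt\nu}\big(1+\cD_2^{1/2}\big).
$$
The right-hand side of~\eqref{eq:top} is thus at most $\varrho^2+C_B\cD_2^{1/2}$. Its integral is bounded by $C_B(\sqrt t+\eps^2)\le1$. The constants in the equivalence of norms do not depend on $K$, and the lemma follows.
\end{proof}

\subsection{The Chapman-Enskog remainder}

\begin{lem}\label{lem:H}
Under~\eqref{eq:boot},
$$
\sup_{[0,t]}\|H\|^2_{\XX^4}+\frac1{\eps^2\nu}\int_0^t\|H\|^2_{\YY^4}\le C_1 .
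$$
\end{lem}

\begin{proof}
By~\eqref{eq:G}, we have $(\eps\partial_t+v\cdot\nabla)H=\kappa^{-1}LH+S$, with
$$
S=\frac1\nu Q(G,G)+\pi(v\cdot\nabla G)-\frac1\eps L\big(\Gamma(\bV)(1-J)\nabla\bV\big)-\nu(\eps\partial_t+v\cdot\nabla)G^\flat .
$$
We estimate these four terms in $H^4(Y')$. The first one is bounded by $C\nu^{-1}\|G\|_{\XX^4}\|G\|_{\YY^4}\le\nu^{-1/2}\varrho$, and the second one by $C_1\|G\|_{\XX^5}$. By~\eqref{eq:J}, the third one is bounded by $C_1\nu\|\nabla\bV\|_{5,-}$. The last one is bounded by
$$
C_1\nu\big(\|(\nabla\bV,\eps\partial_t\bV)\|_{5,-}+\|(\nabla\bV,\eps\partial_t\bV)\|_{H^4}\|\bV\|_{H^5}\big).
$$
Lemma~\ref{lem:basic} thus gives $\sqrt\nu\,\|S\|_{H^4(Y')}\le C_1\cD_1^{1/2}+\varrho$.

For $|\alpha|\le4$, the function $\partial^\alpha H$ is microscopic. By~\eqref{eq:mu} and~\eqref{eq:comm},
$$
\eps\ddt\|\partial^\alpha H\|_\mu^2+\frac c\kappa\|\partial^\alpha H\|^2_{\YY^0}\le C_B\|\partial^\alpha H\|^2+\frac{C_1}\kappa\|H\|^2_{\YY^{|\alpha|-1}}+C\kappa\|S\|^2_{H^4(Y')} .
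$$
The first term on the right comes from the derivatives of $\mu$. It is absorbed for small $\eps$, because $Y\subset X$ and $\kappa\le\eps$. The second one is absent if $\alpha=0$. We divide by $\eps$, integrate in time and argue by induction on $|\alpha|$. The result follows, since $\|H(0)\|_{\XX^4}\le C_0$ and $\kappa/\eps=\nu$.
\end{proof}

\subsection{Velocity and pressure}

By~\eqref{eq:CE} and $\nabla T=T(\nabla s+\frac25\eps\zeta^{-1}\nabla p)$, we have
\begin{equation}\label{eq:closure}
\Sigma(G)=-\eps\nu\lambda\sigma(Ju)+\Sigma(H),\qquad -\frac{2q(G)}{5P}=\nu\beta\Big(\nabla Js+\frac{2\eps}{5\zeta}\nabla Jp\Big)-\frac{2q(H)}{5P}.
\end{equation}
Moreover, since $\nabla P=\eps P\zeta^{-1}\nabla p$,
$$
h=-\Div\frac{2q(G)}{5P}+\eps h_1,\qquad h_1:=-\frac2{5P}\Big(\Sigma(G):\nabla u+\frac1\zeta q(G)\cdot\nabla p\Big).
$$
The singular source in the equation for $p$ is removed by the change of unknown
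$$
W:=(u-d,\,p),\qquad d:=\nu\beta\nabla Js .
$$
Indeed,~\eqref{eq:fluid} shows that $W$ solves~\eqref{eq:W}, with
\begin{equation}\label{eq:R}
\sqrt\nu\,R=\nu\cV\big(J(u,p)-W\big)-\frac1\eps\Big(\frac1\rho\Div\Sigma(H),\ \frac{2\zeta}3\Div\frac{q(H)}P\Big)+\Big(-D_td,\ \frac53\zeta h_1\Big).
\end{equation}

\begin{lem}\label{lem:up}
Under~\eqref{eq:boot}, $\|R\|_{L^2_tH^3}\le C_1$ and $\mathsf N_2(t)\le C_1$.
\end{lem}

\begin{proof}
By~\eqref{eq:J} and Lemma~\ref{lem:basic}, we have $\|d\|_{H^4}\le C_1\sqrt\nu$ and
\begin{equation}\label{eq:d}
\|d\|_{H^5}+\|(1-J)(u,p)\|_{H^5}\le C_1\big(1+\nu\|\nabla\bV\|_{5,-}\big)\le C_1\cD_1^{1/2}+\varrho .
\end{equation}
This controls the first term of~\eqref{eq:R}, since $\cV:H^5\to H^3$ has norm at most $C_1$. Next,
$$
D_td=\nu(D_t\beta)\nabla Js+\nu\beta\big(\nabla J(h-u\cdot\nabla s)+u\cdot\nabla\nabla Js\big).
$$
By~\eqref{eq:B1} and~\eqref{eq:B2}, it follows that
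$$
\nu^{-1/2}\|D_td\|_{H^3}\le C_1\|h\|_{H^4}+C_B,\qquad \nu^{-1/2}\|h_1\|_{H^3}\le C_B\nu^{-1/2}\|G\|_{\YY^4}\le\varrho .
$$
Altogether,
$$
\|R\|_{H^3}\le C_1\Big(\cD_1^{1/2}+\frac1{\eps\sqrt\nu}\|H\|_{\YY^4}\Big)+\varrho .
$$
Lemma~\ref{lem:H} gives the first claim.

We now apply Proposition~\ref{prop:fluid} with $K_1=C_1$ and $K_2=\sqrt{B_2}$. By~\eqref{eq:B3}, the exponential factor is at most $e^{C_B\sqrt t}\le2$. We return from $W$ to $(u,p)$ by means of the bounds on $d$. Together with Lemma~\ref{lem:H}, this proves the second claim.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:1}}

Take $B_1:=2C_0$, with $C_0$ from Lemma~\ref{lem:top}. Then take $B_2:=2C_1$, with $C_1$ from Lemma~\ref{lem:up}. We may assume that $C_0\ge\cE_1(0)$ and $C_1\ge\cE_2(0)$. Choose $t_0$ and $\eps_0$ so small that the previous lemmas apply. This choice does not involve $\nu$.

Under~\eqref{eq:boot}, estimate~\eqref{eq:B1} gives
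$$
\|\bU(t)-\bU(0)\|_{L^\infty}\le C_Bt,\qquad \|F-M\|_{\XX^4}\le C_B\eps .
$$
After decreasing $t_0$ and $\eps_0$, the field $\bU$ stays away from the boundary of $\cK$, and Lemma~\ref{lem:local} applies at each time. Thus the solution exists, is unique and nonnegative, and can be continued as long as~\eqref{eq:boot} holds. By Lemmas~\ref{lem:top} and~\ref{lem:up}, $\mathsf N_i\le B_i/2$ during that time. By continuity,~\eqref{eq:boot} holds up to $t_0$, and (i) follows from~\eqref{eq:B1}.

For (ii), it only remains to note that, by~\eqref{eq:J} and~\eqref{eq:B3},
$$
\nu\|G_1-G^\flat\|_{L^2_t\YY^4}\le C_1\kappa\,\big\|\nu\|\nabla\bV\|_{5,-}\big\|_{L^2_t}\le C_1\eps\nu .\eqno\qed
$$

\section{Hydrodynamical limit}\label{sec:limit}

From now on, $B_1$ and $B_2$ are fixed, and all the estimates of Section~\ref{sec:nonlinear} hold on $[0,t_0]$ with uniform constants.

\subsection{Reformulation of the problem and compactness}

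Since $\zeta=1+\eps p/5$, equation~\eqref{eq:W} can be written
\begin{equation}\label{eq:fast}
\eps\partial_tW+\cA W=\eps\widetilde R,\qquad \|\widetilde R\|_{L^2_tL^2}\le C .
\end{equation}
The conservation of momentum reads
\begin{equation}\label{eq:mom}
\partial_t(\rho u)+\Div(\rho u\otimes u)+\frac1{\eps^2}\nabla P+\frac1\eps\Div\Sigma(G)=0,\qquad \frac1\eps\|\Sigma(G)\|_{L^2_tH^3}\le C\sqrt\nu,
\end{equation}
where the bound comes from~\eqref{eq:closure} and Lemma~\ref{lem:H}.

In this subsection and the next one, we are in the setting of Theorem~\ref{theo:2}-(i). The sequence $s^n$ is bounded in $L^\infty_tH^4$, and $\partial_ts^n$ is bounded in $L^\infty_tH^3$. Up to a subsequence,
$$
s^n\to s^0\ \text{ in }C_tH^3_{\rm loc},\qquad (u^n,p^n)\rightharpoonup(u^0,p^0)\ \text{ weakly-$*$ in }L^\infty_tH^4 .
$$
The limit $s^0$ is bounded in $H^4$ and Lipschitz in time with values in $H^3$, and $\nu_0s^0\in L^\infty_tH^5$. Set $T^0:=e^{s^0}$ and $\rho^0:=1/T^0$. Then $F^n\to M_{\rho^0,0,T^0}$ in $C_tH^3_{\rm loc}(X)$, and $d^n\to d^0:=\frac25\nu_0k(T^0)\nabla T^0$ in $C_tH^3_{\rm loc}$. For the latter, we use $\|d^n\|_{H^4}\le C\sqrt{\nu_n}$ and interpolation. Passing to the limit in~\eqref{eq:fast}, we obtain
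\begin{equation}\label{eq:constraint}
p^0=0,\qquad \Div(u^0-d^0)=0 .
\end{equation}
By~\eqref{eq:mom}, $\partial_t\mathbb P(\rho^nu^n)$ is bounded in $L^2_tL^2$. Hence
\begin{equation}\label{eq:slow}
\mathbb P(\rho^nu^n)(t)\rightharpoonup\mathbb P(\rho^0u^0)(t)\quad\text{weakly in $L^2$, uniformly in }t .
\end{equation}
In particular,~\eqref{eq:ic} holds.

\subsection{Decay of acoustic waves}

Let $\cA_t$ and $(\cdot,\cdot)_t$ denote the operator $\cA$ and the scalar product $(\cdot,\cdot)_s$ associated with $s=s^0(t)$. With domain $\{(w,r)\in L^2:\Div w,\nabla r\in L^2\}$, the operator $\cA_t$ is skew-adjoint. Its kernel is $\{(w,0):\Div w=0\}$.

\begin{lem}\label{lem:eig}
The operator $\cA_t$ has no nonzero eigenvalue.
\end{lem}

\begin{proof}
Let $\cA_t(w,r)=iy(w,r)$, with $y\in\R\setminus\{0\}$, and write $s=s^0(t)$. Then $-\Div(e^s\nabla r)=\ell r$, with $\ell=\frac35y^2>0$. The function $\psi:=e^{s/2}r\in H^1$ therefore solves
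$$
-\Delta\psi+\mathcal W\psi=\ell\psi,\qquad \mathcal W:=e^{-s/2}\Delta e^{s/2}+\ell(1-e^{-s})\in L^2(\R^3).
$$
By the theorem of Koch and Tataru~\cite{KT}, a Schr\"odinger operator on $\R^N$ with potential in $L^{(N+1)/2}$ has no positive eigenvalue. For $N=3$, this gives $\psi=0$. Hence $r=0$ and $w=0$.
\end{proof}

\begin{lem}\label{lem:strong}
We have $(u^n,p^n)\to(u^0,0)$ in $L^2(0,t_0;H^3_{\rm loc})$.
\end{lem}

\begin{proof}
Let $W^0:=(u^0-d^0,0)$. The sequence $W^n$ is bounded in $L^\infty_tH^4$. By Rellich's theorem, it is enough to show that, for each $\Psi\in C^\infty_c(\R^3)^4$,
$$
\int_0^{t_0}\big|(W^n(t)-W^0(t),\Psi)_t\big|^2\dd t\to0 .
$$
Write $\Psi=\Psi_0(t)+\Psi_1(t)$, where $\Psi_0(t)$ lies in the kernel of $\cA_t$ and $\Psi_1(t)$ is orthogonal to it for $(\cdot,\cdot)_t$. Both are continuous in $t$ with values in $L^2$. The contribution of $\Psi_0$ tends to zero by~\eqref{eq:slow}, the convergence of $\rho^n$ and $d^n$, and dominated convergence. By~\eqref{eq:constraint}, $(W^0(t),\Psi_1(t))_t=0$. It remains to prove that
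$$
I_n:=\int_0^{t_0}\big|(W^n(t),\Psi_1(t))_t\big|^2\dd t\to0 .
$$

Fix $\tau_0>0$. By translation in time and uniform continuity of $\Psi_1$ and $s^0$,
$$
I_n=\int_0^{t_0-\eps_n\tau_0}\frac1{\tau_0}\int_0^{\tau_0}\big|(W^n(t+\eps_n\tau),\Psi_1(t))_t\big|^2\dd\tau\dd t+o(1).
$$
For fixed $t$, equation~\eqref{eq:fast} shows that $Z^n(\tau):=W^n(t+\eps_n\tau)$ solves
$$
\partial_\tau Z^n+\cA_tZ^n=\eps_n\widetilde R^n(t+\eps_n\tau)+\Big(\big(e^{s^0(t)}-e^{s^n(t+\eps_n\tau)}\big)\nabla p^n(t+\eps_n\tau),\ 0\Big).
$$
The first source is $O(\sqrt{\eps_n\tau_0})$ in $L^1(0,\tau_0;L^2)$. The second one is bounded in $L^2$ and tends to zero in $L^2_{\rm loc}$, hence weakly in $L^2$. By Duhamel's formula, for each $t$ and $\tau$,
$$
(Z^n(\tau),\Psi_1(t))_t=\big(W^n(t),e^{\tau\cA_t}\Psi_1(t)\big)_t+o(1).
$$
The average over $\tau$ of the square of the main term is a quadratic form in $W^n(t)$. We bound this form by its Hilbert-Schmidt norm. Dominated convergence then gives
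$$
\limsup_{n\to\infty}I_n\le C\int_0^{t_0}\Big(\frac1{\tau_0^2}\int_0^{\tau_0}\!\!\int_0^{\tau_0}\big|\big(e^{(\tau-\tau')\cA_t}\Psi_1(t),\Psi_1(t)\big)_t\big|^2\dd\tau\dd\tau'\Big)^{1/2}\dd t .
$$
By Lemma~\ref{lem:eig}, the spectral measure of $\Psi_1(t)$ has no atom. By Wiener's theorem, the integrand tends to zero as $\tau_0\to\infty$ for each $t$. It is also bounded, so $I_n\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:2}}

\begin{proof}[Proof of Theorem~\ref{theo:2}-(i)]
\textit{Step 1. The limit equations.}
By Lemma~\ref{lem:strong}, we can pass to the limit in $\partial_t\rho+\Div(\rho u)=0$ and in the convection term of~\eqref{eq:mom}. The pressure term disappears against divergence-free test fields, and the constraint in~\eqref{eq:lim} is~\eqref{eq:constraint}. If $\nu_0=0$, the stress tends to zero by~\eqref{eq:mom}, and we obtain~\eqref{eq:euler}.

Assume now that $\nu_0>0$, and let $\widetilde\Sigma(g):=\Sigma(L^{-1}g^\perp)$. By Lemma~\ref{lem:mu} with $a/2$ in place of $a$, this functional is bounded on $Y'$ and on $\wv X$, and it is smooth in $\bU$. Applying it to~\eqref{eq:G}, we get
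$$
\frac1\eps\Sigma(G)=-\nu\lambda\sigma(u)+\nu\eps\widetilde\Sigma(\partial_tG)+\widetilde\Sigma\big(\nu\,v\cdot\nabla G-Q(G,G)\big).
$$
The second term tends to zero in the sense of distributions, because $G$ and $\partial_t\bU$ are bounded. By Theorem~\ref{theo:1}-(ii), $G^n\to\nu_0G^0_1$ in $L^2_tH^2_{\rm loc}(Y)$, where $G_1^0$ is the Chapman-Enskog correction of $M_{\rho^0,0,T^0}$. By~\eqref{eq:Q}, the last term thus converges to $\nu_0^2\,\widetilde\Sigma(v\cdot\nabla G^0_1-Q(G^0_1,G^0_1))$.

Now $G_1^0$ is linear in $\nabla T^0$, with coefficients depending on $T^0$. The last tensor is therefore linear in $\nabla^2T^0$ and $\nabla T^0\otimes\nabla T^0$. It is symmetric, traceless and covariant under orthogonal transformations. Hence there are smooth functions $\tau_1,\tau_2$, depending only on $Q$, such that
\begin{equation}\label{eq:tau}
\widetilde\Sigma\big(v\cdot\nabla G^0_1-Q(G^0_1,G^0_1)\big)=\big(\tau_1(T^0)\nabla^2T^0+\tau_2(T^0)\nabla T^0\otimes\nabla T^0\big)^\circ,
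\end{equation}
where $\circ$ denotes the traceless part. The trace only modifies $\Pi$, and we obtain~\eqref{eq:lim}.

\medskip\noindent
\textit{Step 2. Uniqueness.}
It remains to show that strong solutions are unique, which implies that the whole sequence converges. If $\nu_0=0$, this is the classical $L^2$ estimate on the difference of two solutions, which applies because $\nabla\rho$, $\nabla u$ and $\nabla\Pi$ are bounded.

Let $\nu_0>0$, and set $w:=u-\frac25\nu_0k\nabla T$. Then $\Div w=0$ and $\rho(u-w)$ is a gradient. The system takes the form
$$
\partial_tT-\tfrac25\nu_0Tk\,\Delta T=g_1(T,\nabla T,w),\qquad \rho\,\partial_tw+\nabla\Pi'-\nu_0\Div(\lambda\sigma(w))=\Div g_2+g_3,
$$
where $g_1$ is smooth and $g_2,g_3$ are smooth functions of $(T,\nabla T,\nabla^2T,w)$. All these arguments are bounded, as is $\nabla w$. Moreover $\partial_tw\in L^\infty_tL^2$, and~\eqref{eq:ic} determines $w(0)$, because $w\mapsto\mathbb P(\rho w)$ is an isomorphism of the divergence-free subspace of $L^2$.

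Let $(\theta,z)$ be the difference of two solutions $(T_i,w_i)$. We test the first equation against $(1-\Delta)\theta$ and the second one against $z$. Using $\|\theta\|_{L^\infty}\lesssim\|\theta\|_{H^2}$ for the term $(\rho_1-\rho_2)\partial_tw_2$, we find
\begin{align*}
\ddt\|\theta\|^2_{H^1}+c\|\theta\|^2_{H^2}&\le C\big(\|\theta\|^2_{H^1}+\|z\|^2\big),\\
\ddt\int\rho_1|z|^2\dd x+c\|z\|^2_{H^1}&\le C\big(\|\theta\|^2_{H^2}+\|z\|^2\big),
\end{align*}
with constants depending on $\nu_0$ and on the solutions. We add a large multiple of the first inequality to the second one, and conclude by Gronwall's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:2}-(ii)]
Let $s^0:=-\log\rho^0$, and let $\Pi$ be the Euler pressure with zero mean. It solves $\Div(e^{s^0}\nabla\Pi)=-\Div(u^0\cdot\nabla u^0)$. By elliptic regularity, $\nabla\Pi\in L^\infty_tH^3$ and $\partial_t\Pi\in L^\infty_tL^2$. The differences $Z:=W-(u^0,\eps\Pi)$ and $z:=s-s^0$ satisfy
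\begin{align*}
D_tZ+\frac\zeta\eps\cA Z&=\nu\cV W+\sqrt\nu\,R-\Big((u-u^0)\cdot\nabla u^0+(\zeta e^s-e^{s^0})\nabla\Pi,\ \eps D_t\Pi\Big),\\
D_tz&=h-(u-u^0)\cdot\nabla s^0 .
\end{align*}
We have $\|u-u^0\|\le\|Z\|+C\sqrt\nu$ and $\|h\|_{L^\infty}\le C$. By~\eqref{eq:B2}, $\|h\|\le\sqrt\nu\,\varrho$. The two right-hand sides are thus bounded in $L^2$ by
$$
C\big(\|Z\|+\|z\|+\eps\big)+C\sqrt\nu\,(1+\|R\|+\varrho).
$$
As in Step 1 of the proof of Proposition~\ref{prop:fluid}, $\eps^{-1}(\zeta\cA Z,Z)_s=O(\|Z\|^2)$. Gronwall's lemma, applied to $(Z,Z)_s+\|z\|^2$, yields
$$
\sup_{[0,t_1]}\|(Z,z)\|\le C\big(\|(Z,z)(0)\|+\eps+\sqrt\nu\big).
$$
Finally, $\|(Z,z)\|$ and $\mathsf d$ are comparable up to $O(\eps+\sqrt\nu)$.
\end{proof}

\appendix
\section{Local existence for fixed parameters}\label{app}

\begin{lem}\label{lem:local}
For each $B>0$, there is $\eta>0$ with the following property. Let $F_0\ge0$ be such that $\bU_0:=U(F_0)\in\cK$ and
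$$
\|\bU_0-\bar\bU\|_{H^4}\le B,\qquad \|F_0-M(\bU_0)\|_{\XX^4}\le\eta,\qquad \|F_0-M_{1,0,1}\|_{\XX^5}\le B' .
$$
Then~\eqref{eq:kin} has a nonnegative solution with datum $F_0$ and $F-M_{1,0,1}\in C_t\XX^5\cap L^2_t\YY^5$, on an interval whose length depends only on $B,B',\eps,\kappa$. Any other solution in this class coincides with it for short times.
\end{lem}

\begin{proof}
\textit{Step 1. Existence.}
We mollify the density, bulk velocity and temperature of $F_0$. This gives a time-independent Maxwellian $\widetilde M$ with parameters in $\cK$, such that $\|\widetilde M-M(\bU_0)\|_{\XX^4}\le\eta$. Its parameters are controlled in $H^4$ in terms of $B$, and in $H^6$ in terms of $B'$ and $\eta$. Let $\widetilde L$ be the associated linearized operator. In the time variable $t'=t/(\eps\kappa)$, the function $f:=F-\widetilde M$ has to solve
$$
(\partial_{t'}+\kappa v\cdot\nabla-\widetilde L)f=Q(f,f)-\kappa v\cdot\nabla\widetilde M .
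$$
By Lemma~\ref{lem:garding} and Lions' theorem, the linear equation with a source $S\in L^2_{t',x}(Y')$ is well posed in $C_{t'}\XX^0\cap L^2_{t'}\YY^0$.

We equip the spaces $H^5(\Omega;\cdot)$ with the equivalent norms $\|\cdot\|_{H^4}+\vartheta\|\cdot\|_{H^5}$, where $\vartheta\in(0,1]$ is small in terms of $B'$ and $\eta$. By~\eqref{eq:comm} and induction on the number of derivatives, for $t'\le1$ we have, in these norms,
$$
\|f\|_{L^\infty\XX^5}+\|f\|_{L^2\YY^5}\le C(B)\big(\|f(0)\|_{\XX^5}+\|S\|_{L^2H^5(Y')}\big).
$$
The smallness of $\vartheta$ compensates for the $H^5$ norm in~\eqref{eq:comm}. It also ensures that $\|f(0)\|_{\XX^5}\le3\eta$. By the tame product estimate,~\eqref{eq:Q} extends to these norms uniformly in $\vartheta$. Finally, the source $\kappa v\cdot\nabla\widetilde M$ has norm at most $\eta$ on a short enough interval. If $\eta$ is small in terms of $B$, the contraction principle gives a solution of size $O(C(B)\eta)$.

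\medskip\noindent
\textit{Step 2. Uniqueness.}
Two solutions $f_1,f_2$ are both small in $\XX^4$ for short times. By Lemma~\ref{lem:garding} and~\eqref{eq:Q}, their difference $g$ satisfies
\begin{equation}\label{eq:uniq}
\frac{\mathrm d}{\mathrm dt'}\|g\|^2\le C\big(1+\|f_1\|^2_{\YY^2}+\|f_2\|^2_{\YY^2}\big)\|g\|^2 .
\end{equation}
Hence $g=0$.

\medskip\noindent
\textit{Step 3. Nonnegativity.}
Let $g:=\max(-F,0)\le|f|$, and test the equation for $F$ against $-g/\omega$. In the Landau case, the collision term equals $\iint Q(F,g)g/\omega$. For hard spheres, it is at most
$$
\iint\big(Q^+(|F|,g)+Q^+(g,|F|)-Q^-(F,g)\big)\frac g\omega .
$$
We insert $F=\widetilde M+f$ and $|F|\le\widetilde M+|f|$. The last assertion of Lemma~\ref{lem:garding} and~\eqref{eq:Q} then give~\eqref{eq:uniq} with $f_1=f_2=f$. Since $g(0)=0$, we conclude that $F\ge0$.
\end{proof}

\end{document}
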